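\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Conf}{\boldsymbol\Theta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bX}{\mathbf X}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\renewcommand{\Cap}{\mathrm{Cap}}
\newcommand{\Sine}{\mathsf{Sine}}
\newcommand{\Airy}{\mathsf{Airy}}

\title{\large\bf COLLISIONS ON CONFIGURATION SPACE AND THE INFINITE DYSON EQUATION FOR EVERY $\beta>0$}
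\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the infinite-dimensional Dyson equation has a pathwise unique ordered strong solution for every $\beta>0$, from every initial configuration of linear growth whose long-range force converges. Uniqueness requires no growth bound on the solution. Particles collide if and only if $\beta<1$. In that case, almost surely, collision times are dense and every neighbouring pair collides on an unbounded set of times of Hausdorff dimension $(1-\beta)/2$. We identify the solution with the diffusion of the $\Sine_\beta$ Dirichlet form. This extends the dichotomy of Assiotis and Suzuki from quasi-every to every admissible configuration, and confirms a prediction of Tsai. We also prove the capacity dichotomy for $\Airy_\beta$, and sharpen the general criteria for collision and non-collision to matching integral tests.
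\end{abstract}
\tableofcontents

\section{Introduction}

Whether two repelling Brownian particles on the line can meet is decided by Feller's test for their distance. With infinitely many particles and a long-range force, one must first say which process is meant. There are two standard answers. One is a reversible diffusion on the space $\Conf$ of locally finite point measures on $\R$, defined by a Dirichlet form. The question is then whether
\[
\mathscr C=\{\theta\in\Conf:\theta(\{x\})\ge2\text{ for some }x\in\R\}
\]
has zero capacity, and the conclusions hold outside an unspecified set of initial configurations. The other answer is a system of stochastic equations started from a given configuration. The main example is the infinite Dyson equation
\begin{equation}\label{Dyson}
dX_i(t)=dB_i(t)+\frac\beta2\lim_{k\to\infty}\sum_{0<|j-i|\le k}\frac{dt}{X_i(t)-X_j(t)},\qquad i\in\Z .
\end{equation}

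Assiotis and Suzuki \cite{AS1} gave general capacity criteria, and deduced that $\mathscr C$ is polar for the $\Sine_\beta$ form exactly when $\beta\ge1$. They left open the construction of strong solutions to \eqref{Dyson} for $\beta<1$, where Tsai \cite[Remark 1.1]{Tsai} had predicted collisions. They also expected their diffusion to correspond to \eqref{Dyson} for all $\beta$, and the same threshold to hold for $\Airy_\beta$.

This paper settles these questions. We first replace the two criteria of \cite{AS1} by integral tests. Our central result is then that \eqref{Dyson} is strongly well posed for every $\beta>0$, on an explicit set of initial configurations, and we describe the collisions from each of them. Finally we return to the $\Sine_\beta$ and $\Airy_\beta$ diffusions.

\paragraph{Literature comparison}
The capacity approach to collisions in one dimension goes back to H.~Osada \cite{Osa04}. For Gibbs measures, Inukai \cite{Inukai} gave necessary and sufficient conditions in terms of the potential. After \cite{AS1}, Assiotis and Suzuki \cite{AS2} proved that $\Sine_\beta$ is tail trivial, and deduced that for $\beta<1$ a collision occurs almost surely from quasi-every configuration. We do not use tail triviality.

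For $\beta=1,2,4$, equation \eqref{Dyson} was solved in \cite{Osa12,OT}. For $\beta\ge1$, Tsai \cite{Tsai} proved strong existence and pathwise uniqueness when $x_j=\rho j+O(|j|^{1-\kappa})$ and the averaged $p$-th powers of the gaps are bounded for some $p>1$. His uniqueness holds among solutions that keep these bounds. Assiotis and Li \cite{AL} extended the approximation theory within that class; for $\beta=2$ they also construct determinantal processes from much more general data. Recently S.~Osada \cite{SOsada} constructed weak solutions of the $\Sine_\beta$ and $\Airy_\beta$ equations from the Dirichlet forms, for all $\beta>0$ and quasi-every initial configuration. To our knowledge, strong existence and uniqueness are new for $\beta<1$, and uniqueness without a growth condition on the solution is new for every $\beta$.

Our proof of uniqueness combines three known ideas. They are the comparison principle for Dyson Brownian motion (see \cite{AGZ,BDLL}), the link between order preservation and $L^1$ contraction \cite{CT}, and the algebraic identity behind the Burgers equation for the Stieltjes transform \cite{RS}. Particles were recovered from that transform by Huang and Zhang \cite{HZ} and in \cite{AL}; Lemma~\ref{l:recover} plays a similar role here. For finitely many particles, the absence of multiple collisions is due to C\'epa and L\'epingle \cite{CL07}, whose block variances we use, and the dimension $(1-\beta)/2$ is due to Hufnagel and Andraus \cite{HA}.

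\subsection{Setting}

\paragraph{Dirichlet form and capacity}
We use the framework of \cite{AS1}. The space $\Conf$ has the vague topology, $I_r=(-r,r)$, and $\langle f,\theta\rangle=\int f\,d\theta$. For $\theta=\sum_i\delta_{x_i}$ put $\theta^{[2]}(g)=\sum_{i\ne j}g(x_i,x_j)$. A function $F$ on $\Conf$ is local and smooth if it depends only on some $\theta|_{I_r}$ and is smooth in the positions of the particles in every bounded window. For a probability measure $\mu$ on $\Conf$, set
\[
\mathbb D[F]=\frac12\sum_i|\partial_{x_i}F|^2,\qquad \cE(F,F)=\int\mathbb D[F]\,d\mu,\qquad \cE_1(F)=\cE(F,F)+\|F\|^2_{L^2(\mu)}.
\]
Let $\cD_\infty$ consist of the bounded local smooth functions of finite energy. If $(\cE,\cD_\infty)$ is closable, its closure is $(\cE,\cD)$. For open $O$, the capacity $\Cap(O)$ is the infimum of $\cE_1(u)$ over $u\in\cD$ with $u\ge1$ a.e.\ on $O$. For other sets one takes the infimum over open supersets, and ``q.e.'' means outside a set of capacity zero.

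A quasi-regular closure has an associated diffusion $(\bX_t,\PP_\gamma)$. With $\tau_{\mathscr C}=\inf\{t>0:\bX_t\in\mathscr C\}$, we have \cite[Section 3.1]{CF}
\begin{equation}\label{polar}
\Cap(\mathscr C)=0\iff\PP_\gamma[\tau_{\mathscr C}<\infty]=0\ \text{ for q.e. }\gamma .
\end{equation}

\paragraph{Solutions}
Filtrations satisfy the usual conditions, and $(B_i)$ are independent standard Brownian motions for the filtration. A \emph{solution} of \eqref{Dyson} is a family of continuous adapted processes such that, almost surely:
\begin{itemize}
\item for every $t$, the sequence $(X_i(t))_{i\in\Z}$ is nondecreasing and locally finite;
\item for a.e.\ $t$ the particles are distinct and the limits in \eqref{Dyson} exist; these limits are locally integrable in $t$, and \eqref{Dyson} holds in integrated form.
\end{itemize}
It is \emph{strong} if it is adapted to the augmented filtration of $(B_i)$.

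Let $\cX$ be the set of nondecreasing sequences $x\in\R^\Z$ such that
\[
0<\liminf_{|j|\to\infty}\frac{x_j}j\le\limsup_{|j|\to\infty}\frac{x_j}j<\infty
\quad\text{and}\quad
\sum_{j\ge j_0}\Bigl(\frac1{x_j}+\frac1{x_{-j}}\Bigr)\ \text{converges for large }j_0 .
\]
Given the first condition, the second says exactly that the tails of the series in \eqref{Dyson} converge. Multiple points are allowed, and $x$ need not have an asymptotic density.

Let $\Lambda_N=\{j\in\Z:|j|\le N\}$. We write $X^N$ for the ordered solution of
\begin{equation}\label{finite}
dX^N_i=dB_i+\frac\beta2\sum_{j\in\Lambda_N\setminus\{i\}}\frac{dt}{X^N_i-X^N_j},\qquad X_i^N(0)=x_i,\quad i\in\Lambda_N .
\end{equation}
By \cite{CL97}, for every $\beta>0$ and every nondecreasing initial vector, this solution exists, is unique and strong, and has reciprocal gaps that are locally integrable in time.

\subsection{Main results}

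\paragraph{Non-collision criterion} We use the convention $1/0=\infty$.

\begin{assumption}\label{a:non}
The form $(\cE,\cD_\infty)$ is closable, and $\mu$ has a locally integrable second correlation function $\rho_2$. For every bounded interval $J$ and every $\eps>0$,
\[
\int_0^\eps\frac{dt}{g_J(t)}=\infty,\qquad\text{where } g_J(t)=\int_J\rho_2(x,x+t)\,dx .
\]
\end{assumption}

\begin{thm}[Non-collision]\label{t:non}
Under Assumption~\ref{a:non}, $\Cap(\mathscr C)=0$.
\end{thm}

Theorem 1.2 of \cite{AS1} assumes $\rho_2(x,y)\le C|x-y|$ together with a bound on the third correlation function. Here the latter need not exist.

\paragraph{Collision criterion} The converse test involves the same integral.

\begin{assumption}\label{a:col}
The form $(\cE,\cD_\infty)$ is closable. There are $\delta>0$, a nonzero finite measure $\nu$ on $\R\times\Conf$, and a Borel function $w:(0,\delta)\times\R\times\Conf\to[0,\infty)$ such that
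\begin{equation}\label{minor}
\int F\,d\mu\ge\int\!\!\int_0^\delta F(\eta+\delta_x+\delta_{x+t})\,w(t,x,\eta)\,dt\,\nu(dx\,d\eta)
\end{equation}
for all Borel $F\ge0$, and $\mathcal R(x,\eta)=\int_0^\delta w(t,x,\eta)^{-1}dt$ is finite $\nu$-a.e.
\end{assumption}

\begin{thm}[Collision]\label{t:col}
Under Assumption~\ref{a:col},
\[
\Cap(\mathscr C)\ge(2+\delta^{-2})^{-1}\int\mathcal R^{-1}\,d\nu>0 .
\]
\end{thm}

Assumption 1.3 of \cite{AS1} implies ours with $w=ct^\beta$, $\beta<1$: one absorbs the other particles of the window into $\eta$. Proposition~\ref{p:gibbs} shows that both integral tests are sharp.

\paragraph{The Dyson equation} The next two theorems are the core of the paper.

\begin{thm}[Well-posedness]\label{t:wp}
Let $\beta>0$ and $x\in\cX$. Equation \eqref{Dyson} has a strong solution $X$ with $X(0)=x$. Every solution started from $x$ and driven by the same Brownian motions is indistinguishable from $X$. Almost surely $X(t)\in\cX$ for all $t$. For each $i$, $X_i^N\to X_i$ in probability, uniformly on compact time intervals.
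\end{thm}

\begin{thm}[Dichotomy for every initial configuration]\label{t:dich}
Let $\beta>0$ and $x\in\cX$. For the solution $X$ started from $x$, put $Z_i=\{t>0:X_i(t)=X_{i+1}(t)\}$. The following hold almost surely.
\begin{enumerate}[(a)]
\item If $\beta\ge1$, every $Z_i$ is empty.
\item If $\beta<1$, the sets $Z_i$ are unbounded and pairwise disjoint, and
\[
\dim_{\mathrm H}(Z_i\cap U)=\frac{1-\beta}2
\]
for every open interval $U$ that meets $Z_i$.
\item If $\beta<1$, then $\bigcup_iZ_i$ is dense in $(0,\infty)$.
\end{enumerate}
\end{thm}

\subsection{Examples}

Let $\Sine_\beta$ have intensity one. Its form is closable, with quasi-regular closure, for every $\beta>0$ \cite[Theorem 1.5]{AS1}.

\begin{thm}[$\Sine_\beta$]\label{t:sine}
Let $\beta>0$ and $\mu=\Sine_\beta$. Quasi-every $\gamma$ has an enumeration $x\in\cX$, and $\PP_\gamma$ is the law of $\sum_i\delta_{X_i}$, where $X$ is the strong solution of \eqref{Dyson} from $x$. In particular, Theorem~\ref{t:dich} applies to the diffusion, and for $\beta<1$,
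\[
\PP_\gamma[\tau_{\mathscr C}=0]=1\qquad\text{for q.e. }\gamma .
\]
\end{thm}

For the $\Airy_\beta$ process of \cite{RRV}, the diffusion was constructed for all $\beta>0$ in the preprint \cite{SOsada}. The next theorem is the only place where we rely on that work.

\begin{thm}[Dichotomy for $\Airy_\beta$]\label{t:airy}
Let $\beta>0$ and $\mu=\Airy_\beta$. Then $\Cap(\mathscr C)=0$ if and only if $\beta\ge1$. For q.e.\ $\gamma$, the ordered particles of the diffusion satisfy (a) and (b) of Theorem~\ref{t:dich}, $\PP_\gamma$-almost surely.
\end{thm}

We do not treat the hard-edge $\beta$-Bessel process, which is also mentioned in \cite{AS1}.

\section{Proofs of Theorems~\ref{t:non} and~\ref{t:col}}

\begin{proof}[Proof of Theorem~\ref{t:non}]
Fix $r>0$ and let $\mathscr C_r$ be the set of configurations with a multiple point in $I_r$. By countable subadditivity, it suffices to show $\Cap(\mathscr C_r)=0$. Put $J=I_{r+1}$ and $g=g_J$, which is locally integrable.

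Fix $\eps>0$. For $\kappa>0$, let $q$ be the probability density on $(0,\eps)$ proportional to $(g+\kappa)^{-1}$. Then
\[
\int_0^\eps q^2g\,dt\le\Bigl(\int_0^\eps\frac{dt}{g+\kappa}\Bigr)^{-1},
\]
which is less than $\eps$ for small $\kappa$. Since $q$ is bounded, it is a bounded a.e.\ limit of probability densities in $C_c^\infty(0,\eps)$. One of these, $\tilde q$, still satisfies $\int\tilde q^2g<\eps$. The function $h(t)=\int_{|t|}^\infty\tilde q$ is smooth, equals $1$ near $0$, and vanishes for $|t|\ge\eps$.

Fix $\lambda\in C_c^\infty(J)$ equal to $1$ on $I_r$, and a smooth $\Phi$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. We modify the test function of \cite{AS1} by squaring the pair function:
\[
a(x,y)=\lambda(x)\lambda(y)h(x-y),\qquad S=\theta^{[2]}(a^2),\qquad F=\Phi(S).
\]
Then $F$ is bounded, local and smooth, and equals $1$ on the open set $\{S>1\}\supset\mathscr C_r$. By the Cauchy--Schwarz inequality, the gradient of $S$ in all particle positions satisfies
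\[
|\nabla S|^2\le4\bigl(\theta^{[2]}(|a|\,|\nabla a|)\bigr)^2\le4S\,\theta^{[2]}(|\nabla a|^2).
\]
We have $\Phi'(S)=0$ for $S\ge1$, and $F^2\le CS$. Hence $\mathbb D[F]+F^2\le C\theta^{[2]}(a^2+|\nabla a|^2)$, and
\[
\Cap(\mathscr C_r)\le\cE_1(F)\le C\int_0^\eps(1+\tilde q^2)g\,dt
\]
with $C$ independent of $\eps$. The right side tends to $0$ with $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:col}]
As in \cite{AS1}, we restrict to one-dimensional slices. Let $O\supset\mathscr C$ be open, and let $u\in\cD$ satisfy $u\ge1$ a.e.\ on $O$. Choose $u_n\in\cD_\infty$ converging to $u$ in $\cE_1$ and $\mu$-a.e. For fixed $(x,\eta)$, put $\theta_t=\eta+\delta_x+\delta_{x+t}$ and $v_n(t)=u_n(\theta_t)$. Then $v_n$ is smooth and $v_n'(t)^2\le2\mathbb D[u_n](\theta_t)$, so
\[
\sup_{(0,\delta)}v_n^2\le\Bigl(\int_0^\delta\bigl(\delta^{-1}|v_n|+|v_n'|\bigr)dt\Bigr)^2
\le(2+\delta^{-2})\,\mathcal R\int_0^\delta\bigl(u_n^2+\mathbb D[u_n]\bigr)(\theta_t)\,w\,dt .
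\]
Since $\theta_0\in\mathscr C$, we have $\theta_t\in O$ for small $t$. For $\nu$-a.e.\ $(x,\eta)$, $w$ is positive for a.e.\ $t$, so \eqref{minor} gives $\lim_nv_n(t)\ge1$ for a.e.\ small $t$. The left side of the display therefore has lower limit at least $1$. Divide by $\mathcal R$ and integrate against $\nu$. Fatou's lemma and \eqref{minor} give $\int\mathcal R^{-1}d\nu\le(2+\delta^{-2})\cE_1(u)$.
\end{proof}

\section{Proof of Theorem~\ref{t:wp}}

We show that every solution is the limit of the finite systems \eqref{finite}. Section~\ref{s:conf} proves that no solution can move the $j$-th particle by more than about $|j|^{3/4}$ in bounded time. Section~\ref{s:stab} proves a weighted $\ell^1$ stability estimate under that bound.

\subsection{Auxiliary lemmas}\label{s:aux}

We start in a setting that also covers $\Airy_\beta$. Let $(X_j)_{j\in\Lambda}$ be countably many continuous adapted processes such that $\bX_t=\sum_j\delta_{X_j(t)}$ is continuous in $\Conf$. A site that is empty at time $t_0$ stays at positive distance from all particles for $t$ near $t_0$. Hence only finitely many labels visit a compact set in a bounded time interval. The family is \emph{ordered} if $\Lambda$ is an interval of $\Z$ and $X_j\le X_{j+1}$.

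Let $H$ be a progressively measurable real process, and put
\[
\phi(\xi)=\frac1{1+\xi^2},\qquad A(t)=\sum_j\phi(X_j(t)).
\]
At times when $A<\infty$, define for finite $S\subset\Lambda$
\[
e_S(z)=-H+\sum_j\Bigl(\frac{\mathbf 1_{j\notin S}}{z-X_j}+X_j\phi(X_j)\Bigr),\qquad b_i=e_{\{i\}}(X_i),\qquad s_t(z)=-e_\emptyset(z).
\]
Thus $e_S$ is the force exerted by the particles outside $S$, and $s_t(\ii)=H+\ii A$. The function $e_S$ is nonincreasing on every interval free of those particles. Suppose that the particles of $S$ lie in $[a,b]\subset[-1/\eps,1/\eps]$ and that all others are at distance at least $\eps$ from $[a,b]$. Then on $[a,b]$,
\begin{equation}\label{field}
|e_S+H|\le C_\eps A,\qquad C_\eps^{-1}\sum_{j\notin S}\phi(X_j)\le-e_S'\le C_\eps A .
\end{equation}
For nonreal $z,z'$ we also have
\begin{equation}\label{resolvent}
|s_t(z)-s_t(z')|\le\sum_j\frac{|z-z'|}{|X_j-z|\,|X_j-z'|}.
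\end{equation}

We call $(X,H)$ a \emph{Dyson system} if, almost surely, the particles are distinct and $A<\infty$ for a.e.\ $t$, each $b_i$ is locally integrable in time, and
\[
dX_i=dB_i+\tfrac\beta2\,b_i\,dt,\qquad i\in\Lambda .
\]
Every solution of \eqref{Dyson} is an ordered Dyson system with
\begin{equation}\label{H}
H=\lim_{k\to\infty}\sum_{|j|\le k}X_j\phi(X_j).
\end{equation}
Indeed, order and local finiteness make $\bX$ continuous. Since $|X_j|\to\infty$, the sums in \eqref{Dyson} may be truncated at $|j|\le k$. Subtracting two of them shows that $A<\infty$, and then the limit \eqref{H} exists. The finite systems \eqref{finite} are also ordered Dyson systems with \eqref{H}.

\begin{lemma}\label{l:int}
In an infinite Dyson system, $A+|H|$ is almost surely locally integrable in time.
\end{lemma}

\begin{proof}
Fix a path and a time $t_0$. Choose empty sites $p_0<p_1<p_2$ such that both $(p_0,p_1)$ and $(p_1,p_2)$ contain particles. For $t$ near $t_0$, the particles stay uniformly away from these sites, and the sets $S_1,S_2$ of labels in the two intervals are constant. Put $S=S_1\cup S_2$, and let $\bar e_l$ be the average of $e_S(X_i)$ over $i\in S_l$.

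The forces within $S_l$ cancel, so $\bar e_l$ differs from the average of $b_i$ over $S_l$ by a bounded amount. Thus $\bar e_1$ and $\bar e_2$ are integrable near $t_0$. By \eqref{field}, $\bar e_1-\bar e_2\ge c(A-|S|)$ for some $c>0$, and $|H|\le|\bar e_1|+CA$.
\end{proof}

For $f\in C_c^\infty(\R)$, let $S$ be a finite set containing the labels of all particles in the support of $f$, and put
\begin{equation}\label{L}
\cL_tf=\frac12\sum_{i\in S}f''(X_i)+\frac\beta2\sum_{\{i,j\}\subset S}\frac{f'(X_i)-f'(X_j)}{X_i-X_j}+\frac\beta2\sum_{i:f'(X_i)\ne0}f'(X_i)e_S(X_i).
\end{equation}
The middle sum is over unordered pairs of distinct labels, and difference quotients are extended by continuity. The value does not depend on $S$. Set
\[
M^f_t=\langle f,\bX_t\rangle-\langle f,\bX_0\rangle-\int_0^t\cL_uf\,du .
\]
In a Dyson system, It\^o's formula gives $M^f=\sum_i\int f'(X_i)\,dB_i$. The next lemma is a converse. In particular, it excludes local-time terms at collisions.

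\begin{lemma}\label{l:recover}
There is a countable set $\mathscr F\subset C_c^\infty(\R)$ with the following property. Let $X$ be ordered and let $A+|H|$ be locally integrable. Suppose that the $M^f$, $f\in\mathscr F$, are local martingales with $d\langle M^f,M^g\rangle=\langle f'g',\bX_t\rangle\,dt$. Then $(X,H)$ is a Dyson system for some Brownian motions. If $M^f=\sum_i\int f'(X_i)\,dB_i$ for given $(B_i)$, then these are the driving Brownian motions.
\end{lemma}

\begin{proof}
For $p\in\N$ and $a<b$ in $p^{-1}\Z$, fix a smooth $\chi$ equal to $1$ on $[a,b]$ and supported within distance $1/(2p)$ of it. Let $\mathscr F$ consist of all the functions $\chi(\xi)e^{q\xi}$, $q\in\N$.

\smallskip\noindent\textbf{1. Localisation.}
Fix a finite $\Lambda'\subset\Lambda$ and put $\sigma_0=0$. At time $\sigma_k$, take the least $p$ for which there are $a<b$ in $p^{-1}\Z\cap[-p,p]$ that enclose the particles of $\Lambda'$ and are at distance more than $2/p$ from every particle. Take the first such pair in a fixed ordering. Let $\sigma_{k+1}$ be the next time this distance equals $1/p$, or $\sigma_k+1$ if that is earlier.

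An admissible triple $(p,a,b)$ stays admissible at nearby times, so $p$ is bounded on compact time intervals. Uniform continuity of the finitely many relevant paths then gives $\sigma_k\to\infty$. We work on $[\sigma_k,\sigma_{k+1}]$ and condition on $p,a,b$ and on the set $S$ of labels in $(a,b)$. By \eqref{field}, $e_S(X_i)$ is integrable on this time interval for $i\in S$.

\smallskip\noindent\textbf{2. Convex approximation.}
For $1\le l\le|S|$, $\lambda\in\N$ and $y\in\R^S$, let
\[
F_\lambda(y)=\frac1\lambda\log\sum_{I\subset S,\,|I|=l}\exp\Bigl(\lambda\sum_{i\in I}y_i\Bigr).
\]
This function is symmetric and convex. As $\lambda\to\infty$, it converges uniformly to the sum of the $l$ largest coordinates. The derivative $\pi_i=\partial_iF_\lambda$ is the probability that $i\in I$ under the displayed weights. By Newton's identities, $F_\lambda$ is a smooth function of the sums $\sum_{i\in S}e^{q\lambda y_i}$, $q\le l$. It\^o's formula therefore gives
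\begin{equation}\label{softmax}
dF_\lambda(X)=dM^\lambda+\Gamma_\lambda\,dt+\frac\beta2\sum_{i\in S}\pi_ie_S(X_i)\,dt,
\end{equation}
where
\[
\Gamma_\lambda=\frac\lambda2\sum_{i\in S}\pi_i(1-\pi_i)+\frac\beta2\sum_{\{i,j\}\subset S}\frac{\pi_i-\pi_j}{X_i-X_j}.
\]
The bracket of two such martingales, for any values of $l$ and $\lambda$, is the time integral of the scalar product of the two gradients.

Every term of $\Gamma_\lambda$ is nonnegative, by symmetry and convexity. Since $0\le\pi_i\le1$, equation \eqref{softmax} shows that $\int\Gamma_\lambda\,dt$ is bounded in probability. By Fatou's lemma, $\int\liminf_\lambda\Gamma_\lambda\,dt<\infty$ almost surely.

For $l<|S|$, let $g$ be the gap between the $l$-th and $(l+1)$-th largest particles of $S$. If $g>0$, then $\liminf\Gamma_\lambda\ge\beta/(2g)$. If $g=0$, the $\pi_i$ of the tied particles have a limit in $(0,1)$, so $\Gamma_\lambda\to\infty$. Hence every gap in $S$ is positive at a.e.\ time and has an integrable reciprocal.

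\smallskip\noindent\textbf{3. The limit.}
When $g>0$, $\pi_i$ is within $Ce^{-\lambda g}$ of the indicator that $i$ is among the top $l$ labels. So the first sum in $\Gamma_\lambda$ tends to $0$ and is at most $C\lambda e^{-\lambda g}\le C/g$. For $l=|S|$ it vanishes. By dominated convergence, all drift terms in \eqref{softmax} converge, and the martingales converge in $L^2$.

Subtract the limiting identities for consecutive values of $l$. The processes $X_i-\frac\beta2\int b_i\,dt$, $i\in S$, are then martingales on $[\sigma_k,\sigma_{k+1}]$ with brackets $\delta_{ij}\,dt$. Concatenation and L\'evy's theorem prove the first claim. Under the hypothesis of the second, $dM^\lambda=\sum_i\pi_i\,dB_i$, and the same limit identifies the martingales.
\end{proof}

\subsection{Confinement}\label{s:conf}

Fix $x\in\cX$ and $T>0$. In the rest of this section, a \emph{solution of size} $N$ means $X^N$ if $N<\infty$, and any solution of \eqref{Dyson} from $x$ if $N=\infty$. Labels range over $\Lambda_N$. By \eqref{H},
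\[
s_t(z)=\sum_j\frac1{X_j-z},\qquad e_n(z):=e_{\Lambda_n}(z)=\sum_{|j|>n}\frac1{z-X_j},
\]
with symmetric summation. We write $\cN_t(R)=\bX_t([-R,R])$. Each one-sided estimate below has a mirror image, obtained by replacing $X_j$ with $-X_{-j}$.

\begin{lemma}\label{l:growth}
For a label $j$ and $k\in\N$, $c\in\R$, $\eta\ge1$, put $u_i=(X_i-c)/\eta$ and
\[
Q=k+\sum_{j-k<i\le j}(u_i)_+^8 .
\]
Then $d\log Q=dM+\alpha\,dt$, where $M$ is a martingale with $M_0=0$ and $d\langle M\rangle\le64\eta^{-2}k^{-1/4}dt$. At a.e.\ time at which $X_i\le c$ for all $i\le j-k$,
\[
\alpha\le C_\beta\bigl(1+\eta^{-1}|s_t(c+\ii\eta)|\bigr).
\]
\end{lemma}

\begin{proof}
The bracket has density $64\eta^{-2}Q^{-2}\sum(u_i)_+^{14}\le64\eta^{-2}Q^{-1/4}$.

For the drift, write $\eta s_t(c+\ii\eta)=h+\ii a$, so that $a=\sum_l\phi(u_l)$ and $h=\sum_lu_l\phi(u_l)$. Then
\[
\eta b_i=-h+u_i\phi(u_i)+\sum_{l\ne i}\frac{1+u_iu_l}{u_i-u_l}\,\phi(u_l).
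\]
Let $S=\{i\le j:u_i>0\}$, which lies in $(j-k,j]$ at the times considered. We bound $\sum_{i\in S}u_i^7\eta b_i$. The terms with $l>j$ are negative. If $l\le j$ and $l\notin S$, then $u_l\le0$ and the term is at most $u_i^6\phi(u_l)$. A pair in $S$ with values $u>v>0$ contributes
\[
(1+uv)\phi(u)\phi(v)\,\frac{(u^7+u^9)-(v^7+v^9)}{u-v}\le\phi(v)(7u^6+9u^8).
\]
Consequently
\[
\sum_{i\in S}u_i^7\eta b_i\le C(1+|h|+a)\sum_{i\in S}(1+u_i^8)\le C(1+|h|+a)Q .
\]
The drift of $Q$ is $\eta^{-2}\sum_{i\in S}(28u_i^6+4\beta u_i^7\eta b_i)$, and the It\^o correction for the logarithm is nonpositive.
\end{proof}

The next lemma rules out solutions in which particles rush in from infinity. It is the reason that no growth condition is needed for uniqueness.

\begin{lemma}\label{l:count}
For a solution of infinite size, there is almost surely a finite random $K$ such that, for all $R\ge1$,
\[
\sup_{t\le T}\cN_t(R)\le KR,\qquad\int_0^T|s_t(\ii R)|\,dt\le K(1+\log R).
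\]
\end{lemma}

\begin{proof}
Put $\cN^*(R)=\sup_{t\le T}\cN_t(R)$. Constants may depend on the path.

\smallskip\noindent\textbf{1. A quadratic bound.}
Apply Lemma~\ref{l:growth} with $j=k=2n$, $\eta=1$ and $c\in\N$. By the exponential martingale inequality, the probabilities $\PP[\sup_{t\le T+1}|M_t|>1]$ are summable in $n$. So almost surely, for every $c$, this supremum is at most $1$ for large $n$.

Choose $c\ge\sup_{t\le T+1}X_0(t)$. By Lemma~\ref{l:int} and \eqref{resolvent}, $|s_t(c+\ii)|$ is integrable on $[0,T+1]$. Hence $Q(t')\le CQ(t)$ for $t\le t'\le T+1$ and large $n$, with $C$ independent of $n$.

Choose $t'\in[T,T+1]$ with $A(t')<\infty$. The sequence $\phi(X_n(t'))$ is summable and eventually monotone, so $X_n(t')/\sqrt n\to\infty$. For large $n$ and all $t\le T$ we obtain
\[
n^5\le Q(t')\le CQ(t)\le2Cn\bigl(1+(X_{2n}(t)-c)_+^8\bigr).
\]
Thus $\inf_{t\le T}X_{2n}(t)\ge c'\sqrt n$ for some $c'>0$. With the mirror image, this gives $\cN^*(R)\le CR^2$ for $R\ge1$.

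\smallskip\noindent\textbf{2. A linear bound.}
Take a smooth $f$ with $\mathbf 1_{[-1,1]}\le f\le\mathbf 1_{[-2,2]}$, and put $f_R=f(\cdot/R)$. In \eqref{L} use $S=\{j:|X_j|\le3R\}$. Then $|S|\le10R\operatorname{Im}s_t(\ii R)$, and for $|\xi|\le2R$,
\[
|e_S(\xi)|\le|s_t(\ii R)|+|S|/R+|e_S(\xi)-e_S(\ii R)|\le C|s_t(\ii R)| .
\]
At most $\cN_t(2R)|S|$ pairs contribute to \eqref{L}, each by at most $C/R^2$. Therefore
\[
|\cL_tf_R|\le C\cN_t(2R)\bigl(R^{-2}+R^{-1}|s_t(\ii R)|\bigr).
\]
Also $\langle M^{f_R}\rangle_T\le C\cN^*(2R)/R^2$, and $\PP[\sup_t(M^{f_R}_t-\langle M^{f_R}\rangle_t)\ge R]\le e^{-2R}$. Since $\cN_0(2R)\le CR$, the Borel--Cantelli lemma gives, for all large integers $R$,
\[
\cN^*(R)\le CR+\eps_R\,\cN^*(2R),\qquad\eps_R=C\Bigl(R^{-2}+\int_0^T\frac{|s_t(\ii R)|}R\,dt\Bigr).
\]
By \eqref{resolvent} with $z'=\ii$, the last integrand is at most $|s_t(\ii)|+A(t)$ and tends to $0$ for a.e.\ $t$. Lemma~\ref{l:int} and dominated convergence give $\eps_R\to0$. For large $R$ we may thus iterate with $\eps_R\le1/8$:
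\[
\cN^*(R)\le CR\sum_{l<k}4^{-l}+8^{-k}\cN^*(2^kR).
\]
By Step 1, the last term vanishes as $k\to\infty$. This proves the first bound.

That bound implies $\operatorname{Im}s_t(\ii R)\le C$ for $R\ge1$. The second bound follows from $|\partial_Rs_t(\ii R)|\le R^{-1}\operatorname{Im}s_t(\ii R)$ and Lemma~\ref{l:int}.
\end{proof}

For $m\in\N$, let $\cT_m$ be the set of nondecreasing sequences $y$, indexed by some $\Lambda_N$ with $N\le\infty$, such that
\[
|y_j-x_j|\le(|j|\vee m)^{3/4}\qquad\text{for all }j .
\]
For large $m$ and $|j|\ge m$, such a sequence satisfies $|1/y_j-1/x_j|\le C|j|^{-5/4}$. Hence the infinite elements of $\cT_m$ belong to $\cX$. There are integers $K_0,m_0$ and numbers $\delta_n\to0$, depending only on $x$, such that for $n\ge m\ge m_0$ and $y\in\cT_m$,
\begin{gather}
K_0^{-1}\le y_j/j\le K_0\quad(|j|\ge m),\qquad|y_j|\le K_0m\quad(|j|\le m),\label{tube1}\\
|e_n(0)|\le\delta_n,\qquad|e_n(\xi)-e_n(0)|\le C|\xi|/n\quad\bigl(|\xi|\le n/(2K_0)\bigr),\label{tube2}\\
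|s(\ii n)|\le C,\qquad|s(\ii)|\le Cm .\label{tube3}
\end{gather}
Here $e_n$ and $s$ are computed from $y$, and $C$ depends only on $x$. The bound on $e_n(0)$ uses the convergence of the series in the definition of $\cX$. The remaining bounds in \eqref{tube2} and \eqref{tube3} follow from $\sum_{|j|>n}y_j^{-2}\le C/n$ and
\[
|s(\ii R)|\le\frac{2n+1}R+|e_n(0)|+R\sum_{|j|>n}y_j^{-2}.
\]
Define the stopping time $\sigma_m(X)=\inf\{t:X(t)\notin\cT_m\}$. By continuity, $X(t)\in\cT_m$ for $t\le\sigma_m(X)$.

\begin{prop}\label{p:conf}
For every solution, $\PP[\sigma_m(X)<T]\to0$ as $m\to\infty$. For the finite systems $X^N$, the convergence is uniform in $N$.
\end{prop}

\begin{proof}
Fix an integer $K\ge3K_0$, and let $m\ge m_0$. For each label $j$, put $n=|j|\vee m$. Apply Lemma~\ref{l:growth} and its mirror image with
\[
c=x_j,\qquad\eta=\sqrt n,\qquad k=(K^2+1)n .
\]
Then $Q(0)=k$ and $\PP[\sup_{t\le T}|M_t|>1]\le2e^{-n/(128T)}$. Let $\Omega_{K,m}$ be the event that all these martingales are bounded by $1$ on $[0,T]$. Its probability tends to $1$ as $m\to\infty$, uniformly over solutions.

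Suppose that, for some $\tau\le T$ and all integers $R\ge m$,
\begin{equation}\label{star}
\sup_{t\le\tau}|X_0(t)|\le Km,\qquad\sup_{t\le\tau}\cN_t(R)\le KR,\qquad\int_0^\tau|s_t(\ii R)|\,dt\le\sqrt R .
\end{equation}
For $t\le\tau$, the interval $[-Kn,Kn]$ contains $X_0$ and at most $K^2n$ particles. Since $j-k\le-K^2n$, we get $X_i<-Kn\le x_j$ for $i\le j-k$. Moreover $\operatorname{Im}s_t(\ii n)\le CK$, and $|\xi-\ii n|\le C_K\sqrt n\,|\xi-c-\ii\eta|$ for real $\xi$. So \eqref{resolvent} yields
\[
\eta^{-1}|s_t(c+\ii\eta)|\le n^{-1/2}|s_t(\ii n)|+C_K .
\]
On $\Omega_{K,m}$, Lemma~\ref{l:growth} now gives $Q\le C'k$ on $[0,\tau]$, where $C'$ depends only on $K,T,\beta$. We have $X_j-x_j\le\eta Q^{1/8}$, and likewise for the mirror image. Thus, for $m$ large in terms of $K,T,\beta$,
\begin{equation}\label{half}
\sup_{t\le\tau}|X_j(t)-x_j|\le C''n^{5/8}\le\tfrac12n^{3/4}\qquad\text{for all }j .
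\end{equation}

For a finite system take $K=3K_0$. By \eqref{tube1} and \eqref{tube3}, condition \eqref{star} holds with $\tau=\sigma_m\wedge T$ once $m$ is large, independently of $N$. There are finitely many coordinates, so \eqref{half} and continuity force $\sigma_m\ge T$ on $\Omega_{K,m}$.

For an infinite solution take $\tau=T$. By Lemma~\ref{l:count}, the probability of \eqref{star} tends to $1$ as $m\to\infty$ and then $K\to\infty$. The claim follows from \eqref{half}.
\end{proof}

\subsection{Stability}\label{s:stab}

\begin{prop}\label{p:stab}
Fix $m\ge m_0$. There are numbers $\eps_n\to0$, depending only on $x,m,T,\beta$, with the following property. Let $X$ be a solution of size $N$, where $m\le n<N\le\infty$. Let $Y=X^n$ be driven by the same Brownian motions, and put
\[
V=\sum_{|i|\le n}|\arctan X_i-\arctan Y_i| .
\]
Then $\EE V(\sigma)\le\eps_n$ for every stopping time $\sigma\le T\wedge\sigma_m(X)\wedge\sigma_m(Y)$.
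\end{prop}

\begin{proof}
All sums are over $\Lambda_n$, and constants depend only on $x,m,T,\beta$. For strictly increasing $y$, write $b^n_i(y)=\sum_{j\ne i}(y_i-y_j)^{-1}$. The drifts of $X_i$ and $Y_i$ are $\frac\beta2(b_i^n(X)+e_n(X_i))$ and $\frac\beta2b_i^n(Y)$.

\smallskip\noindent\textbf{1. Comparison.}
Put $u_i=X_i\vee Y_i$ and $v_i=X_i\wedge Y_i$. Both vectors are strictly increasing at a.e.\ time. The processes $u_i-B_i$ and $v_i-B_i$ are absolutely continuous. Almost everywhere, $u_i$ has the drift of $X_i$ and $v_i$ that of $Y_i$ on $\{X_i\ge Y_i\}$, and the other way round on the complement.

On strictly increasing vectors, raising the coordinates other than $y_i$ increases $b^n_i(y)$. Hence the drift of $u_i$ is at most
\[
\tfrac\beta2\bigl(b_i^n(u)+\mathbf 1_{X_i\ge Y_i}|e_n(X_i)|\bigr),
\]
and the drift of $v_i$ is at least $\frac\beta2\bigl(b_i^n(v)-\mathbf 1_{X_i<Y_i}|e_n(X_i)|\bigr)$. Apply It\^o's formula to $V=\sum_i(\arctan u_i-\arctan v_i)$. The drift of $V$ is at most
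\[
G(u)-G(v)+\tfrac\beta2\mathcal J,
\]
where
\[
G(y)=\frac12\sum_i\phi'(y_i)+\frac\beta2\sum_i\phi(y_i)b_i^n(y),\qquad\mathcal J=\sum_i\phi(X_i)|e_n(X_i)| .
\]

\smallskip\noindent\textbf{2. The interior term.}
The identity $\frac{\phi(a)-\phi(b)}{a-b}=-(a+b)\phi(a)\phi(b)$ gives
\[
G(y)=\frac{2-\beta}4\sum_i\phi'(y_i)-\frac\beta2\Bigl(\sum_i\phi(y_i)\Bigr)\Bigl(\sum_iy_i\phi(y_i)\Bigr).
\]
The functions $\phi(\xi)$, $\xi\phi(\xi)$ and $\phi'(\xi)$ are trigonometric polynomials in $\arctan\xi$. So each of the three sums changes by at most $CV$ between $v$ and $u$. Up to time $\sigma$, both $u$ and $v$ lie in $\cT_m$, and the last two sums are bounded by \eqref{tube3}. Thus $|G(u)-G(v)|\le CV$. Since $V(0)=0$, optional stopping for $e^{-Ct}V$ gives
\[
\EE V(\sigma)\le C\,\EE\int_0^\sigma\mathcal J\,dt .
\]

\smallskip\noindent\textbf{3. The boundary term.}
Put $r_i=|e_n(X_i)-e_n(0)|$. The function $e_n$ decreases on $(X_{-n-1},X_{n+1})$, which contains $0$. Hence $X_ie_n(X_i)=X_ie_n(0)-|X_i|r_i$, and
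\[
d\sum_iX_i^2=2\sum_iX_i\,dB_i+\Bigl[2n+1+\beta\binom{2n+1}2+\beta e_n(0)\sum_iX_i-\beta\sum_i|X_i|r_i\Bigr]dt .
\]
Up to time $\sigma$ we have $|X_i|\le Cn$ and $|X_i^2-x_i^2|\le Cn^{7/4}$. Taking expectations,
\begin{equation}\label{virial}
\EE\int_0^\sigma\sum_i|X_i|r_i\,dt\le Cn^{11/4}.
\end{equation}
If $|X_i|>n/(2K_0)$, then $\phi(X_i)\le C|X_i|/n^3$, and we use \eqref{virial}. For the other particles we use \eqref{tube2} and $\sum_i|X_i|\phi(X_i)\le C\log(2n)$. Finally, $|e_n(0)|\sum_i\phi(X_i)\le C\delta_n$. Altogether,
\[
\EE\int_0^\sigma\mathcal J\,dt\le C\Bigl(n^{-1/4}+\frac{\log(2n)}n+\delta_n\Bigr)\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wp}]
In Proposition~\ref{p:stab}, stop also when $V$ reaches a level $\kappa>0$. This gives
\begin{equation}\label{cauchy}
\PP\Bigl[\sup_{t\le T}V>\kappa\Bigr]\le\PP[\sigma_m(X)<T]+\PP[\sigma_m(X^n)<T]+\eps_n/\kappa .
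\end{equation}

\smallskip\noindent\textbf{Uniqueness.}
Let $X$ be any solution of \eqref{Dyson} from $x$. In \eqref{cauchy}, let $n\to\infty$ and then $m\to\infty$, using Proposition~\ref{p:conf}. We find that $X_i^n\to X_i$ in probability, uniformly on $[0,T]$. The $X^n$ are determined by the Brownian motions, so $X$ is too.

\smallskip\noindent\textbf{Existence.}
Apply \eqref{cauchy} with $X=X^N$. Each sequence $(\arctan X^N_i)_N$ is Cauchy in probability for the uniform norm on $[0,T]$. By Proposition~\ref{p:conf}, the variables $\sup_{t\le T}|X_i^N(t)|$ are tight. Since $T$ is arbitrary, $X_i^N$ converges in probability, locally uniformly, to a continuous process $X_i$ adapted to the Brownian filtration.

Passing to an almost surely convergent subsequence shows that
\[
\PP[\sigma_m(X)<T]\le\sup_N\PP[\sigma_m(X^N)<T].
\]
Thus $X$ almost surely stays in some $\cT_m$ during $[0,T]$. In particular $X(t)\in\cX$ for all $t$, and $A+|H|$ is locally bounded, with $H$ given by \eqref{H}.

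Let $f\in C_c^\infty(\R)$. For $X^N$ we have $M^f=\sum_i\int f'(X_i^N)\,dB_i$. On $\cT_m$, only a fixed finite set of labels can meet the support of $f$. Take $S=\Lambda_n$ in \eqref{L}, with $n$ large. The first two sums are continuous functions of finitely many coordinates. By \eqref{tube2}, the third is $O(\delta_n+1/n)$ uniformly on $\cT_m$. We may therefore let $N\to\infty$, and obtain $M^f=\sum_i\int f'(X_i)\,dB_i$ for $X$. By Lemma~\ref{l:recover}, $X$ solves \eqref{Dyson} with the given Brownian motions.
\end{proof}

\section{Proof of Theorem~\ref{t:dich}}

We use the following facts about the squared Bessel process of dimension $D$; see \cite[Chapter XI]{RY} and \cite{Bertoin}. If $D\ge2$, it has no zero at positive times. If $0<D<2$, its zero set is unbounded and meets each open interval of $(0,\infty)$ with positive probability. In that case the zero set almost surely has Hausdorff dimension $1-D/2$ in every open interval that it meets. If $D>1$, the square root is a strong solution of $dR=dW+\frac{D-1}{2R}dt$.

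\begin{prop}\label{p:coll}
Every infinite ordered Dyson system with a deterministic initial configuration satisfies (a) and (b) of Theorem~\ref{t:dich}. It satisfies (c) if infinitely many initial gaps are bounded by a common constant.
\end{prop}

\begin{proof}
\textbf{1. Isolated blocks.}
Let $S$ be a block of $k\ge2$ consecutive labels, with mean position $\bar X$. Put $Q_S=\sum_{i\in S}(X_i-\bar X)^2$ and $D_k=k-1+\beta\binom k2$. It\^o's formula gives
\[
dQ_S=2\sum_{i\in S}(X_i-\bar X)\,dB_i+\Bigl[D_k+\beta\sum_{i\in S}(X_i-\bar X)\bigl(e_S(X_i)-e_S(\bar X)\bigr)\Bigr]dt .
\]
Take one block or two disjoint blocks. Let $Q$ and $D$ be the sums of the corresponding $Q_S$ and $D_k$. Then
\[
dQ=2\sqrt Q\,dW+(D-\kappa Q)\,dt
\]
for a Brownian motion $W$ and a process $\kappa\ge0$.

For rationals $q,\eps>0$, let $\zeta$ be the first time $t\ge q$ at which a chosen block is not contained in $I_{1/\eps}$ or is within distance $\eps$ of a particle outside it. We cap $\zeta$ at $q+1$. By \eqref{field}, $\kappa\le C A$ on $(q,\zeta)$. By Lemma~\ref{l:int}, $E_t=\exp\int_q^t\kappa$ is finite and continuous on $[q,\zeta]$. Since
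\[
d(EQ)=2\sqrt{EQ}\,\sqrt E\,dW+DE\,dt,
\]
the process $EQ$ on $[q,\zeta]$ is a squared Bessel process of dimension $D$, run with the bi-Lipschitz clock $\int_q^tE$. So $Q$ has no zero in $(q,\zeta)$ if $D\ge2$. If $D<2$, its zero set has dimension $1-D/2$ in each open subinterval of $(q,\zeta)$ that it meets. Almost surely, this holds for all the countably many choices of blocks, $q$ and $\eps$.

Consider a collision time $t_0>0$, and take one or two maximal blocks of coinciding particles. They are finite and isolated at time $t_0$, so $t_0\in(q,\zeta)$ for some $q,\eps$. Hence $D<2$. Now
\[
D_2=1+\beta,\qquad D_k\ge2+3\beta\quad(k\ge3),\qquad2D_2>2 .
\]
This proves (a). For $\beta<1$, it shows that exactly one pair collides at $t_0$, so the $Z_i$ are disjoint. Each $Z_i$ is covered by the intervals $(q,\zeta)$ of the block $\{i,i+1\}$. This gives the dimension $1-D_2/2=(1-\beta)/2$ in (b).

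\smallskip\noindent\textbf{2. Occurrence of collisions.}
Let $\beta<1$, $\rho_i=(X_{i+1}-X_i)/\sqrt2$ and $W_i=(B_{i+1}-B_i)/\sqrt2$. Since $e_{\{i,i+1\}}$ decreases, the drift of $\rho_i$ is at most $\beta/(2\rho_i)$. Let $R_i$ be the Bessel process of dimension $1+\beta$ driven by $W_i$ and started from some $L\ge\rho_i(0)$. The difference $\rho_i-R_i$ is absolutely continuous, and its derivative is nonpositive a.e.\ where it is positive. Hence $0\le\rho_i\le R_i$. Every positive zero of $R_i$ belongs to $Z_i$, which is therefore unbounded.

Under the last hypothesis, one value of $L$ serves for infinitely many disjoint pairs $\{i,i+1\}$. The corresponding $R_i$ are independent and identically distributed. Almost surely, every interval with rational endpoints contains a zero of one of them. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dich}]
The solution is an ordered Dyson system. Since $\limsup x_j/j<\infty$, infinitely many gaps of $x$ are bounded by a common constant. Proposition~\ref{p:coll} applies.
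\end{proof}

\section{Examples}

We need three facts about the stationary process $\mu=\Sine_\beta$. Let $U(y)$ be the number of points between $0$ and $y$, minus $|y|$.
\begin{enumerate}[(i)]
\item $\|U(y)\|_{L^2(\mu)}^2\le C\log(2+|y|)$, by \cite{NV}.
\item The variable $\theta([0,1])$ has moments of all orders, by \cite{HV}.
\item Given $\eta=\theta|_{I_r^c}$, the number of points in $I_r$ is determined, and by \cite[Theorem 1.1]{DHLM} their density is proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\prod_i\ \lim_{R\to\infty}\prod_{y\in\eta,\,|y|\le R}|1-x_i/y|^\beta .
\]
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t:sine}]
For $f\in C_c^\infty(\R)$, smooth truncation shows that $u_f=\langle f,\cdot\rangle$ belongs to $\cD$, with $\mathbb D[u_f]=\frac12\langle f'^2,\cdot\rangle$.

\smallskip\noindent\textbf{1. Labelling.}
For $n\ge2$, choose smooth $f_n$ with $\mathbf 1_{[1,n-1]}\le f_n\le\mathbf 1_{[0,n]}$ and $|f_n'|\le2$. By (i), $\cE_1(u_{f_n}-n)\le C\log n$. So the open set $\{|u_{f_n}-n|>n^{3/4}\}$ has capacity at most $Cn^{-3/2}\log n$.

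Let $O_m$ be the union of these sets, and of their analogues on the negative half-line, over $n\ge m$. Then $\Cap(O_m)\to0$. For q.e.\ $\gamma$, the hitting times of $O_m$ therefore tend to infinity $\PP_\gamma$-almost surely \cite[Section 3.1]{CF}. Here we use that the diffusion is conservative, since $1\in\cD$ has zero energy. Consequently $\bX_t([0,n])$ and $\bX_t([-n,0])$ are $n+O(n^{3/4})$, locally uniformly in $t\ge0$.

Fix a nondecreasing enumeration $x\in\R^\Z$ of $\gamma$. It extends uniquely to a continuous ordered enumeration $X(t)$ of $\bX_t$: near any time, count the particles from a site that stays empty. This enumeration is adapted, and
\[
X_j(t)=j+O(1+|j|^{3/4})
\]
locally uniformly in $t$. In particular $x\in\cX$, the limit \eqref{H} exists, and $A+|H|$ is locally bounded. For such configurations, truncation by position and truncation by label give the same principal value. Indeed, at level $R$ they differ by $O(R^{3/4})$ terms of size $O(1/R)$. These configurations have full $\mu$-measure, and on them \eqref{L} defines a function $\cL f(\theta)$.

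\smallskip\noindent\textbf{2. The generator.}
Let $f$ be supported in $I_{r-1}$, and let $S$ label the points in $I_r$. Integration by parts in the sum defining $e_S$ gives
\[
\sup_{I_{r-1}}|e_S|\le C\Bigl(1+|U(r)|+|U(-r)|+\int_{|y|>r}\frac{|U(y)|}{y^2}\,dy\Bigr).
\]
By (ii) and stationarity, $\|U(y)\|_8\le C|y|$ for $|y|\ge1$. With (i), this gives
\[
\|U(y)\|_4\le\|U(y)\|_2^{1/3}\|U(y)\|_8^{2/3}\le C|y|^{3/4}.
\]
So the supremum belongs to $L^4(\mu)$. Since $|\cL f|\le C|S|(|S|+\sup_{I_{r-1}}|e_S|)$, we get $\cL f\in L^2(\mu)$.

Let $v\in\cD_\infty$, and enlarge $r$ so that $v$ depends only on $\theta|_{I_r}$. Since $\beta>0$, the density $p$ in (iii) is locally absolutely continuous in each variable, with $\partial_ip=\beta b_ip$. Conditional integration by parts gives
\[
\cE(u_f,v)=\frac12\int\sum_if'(x_i)\,\partial_iv\,d\mu=-\int v\,\cL f\,d\mu .
\]
This extends to all $v\in\cD$. Hence $u_f$ is in the domain of the generator, with image $\cL f$.

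\smallskip\noindent\textbf{3. Conclusion.}
By Fukushima's decomposition \cite[Chapter 4]{CF}, for q.e.\ $\gamma$ the countably many processes $M^f$, $f\in\mathscr F$, are $\PP_\gamma$-martingales with $d\langle M^f,M^g\rangle=\langle f'g',\bX_t\rangle\,dt$. By Lemma~\ref{l:recover}, $X$ solves \eqref{Dyson}. By Theorem~\ref{t:wp}, it is the strong solution. The last assertion follows from Theorem~\ref{t:dich}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:airy}]
We use the following statement from \cite[Theorems 2.2, 2.3 and 2.5]{SOsada}. The upper form considered there agrees with ours by bounded truncation. For every $\beta>0$, the $\Airy_\beta$ form is closable and its closure is quasi-regular. For q.e.\ $\gamma$, $\PP_\gamma$ is the law of $\sum_{k\in\N}\delta_{Y_k}$, where $Y$ is a continuous weak solution, with locally integrable drifts, of
\[
dY_k=dB_k+\frac\beta2\lim_{r\to\infty}\Bigl(\sum_{l\ne k,\,|Y_l|<r}\frac1{Y_k-Y_l}-\frac{2\sqrt r}\pi\Bigr)dt .
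\]
The labels of $Y$ need not be ordered.

From q.e.\ $\gamma$, the diffusion spends zero time in any given $\mu$-null set. So at a.e.\ time the configuration is simple and infinite, and has finitely many points in $[0,\infty)$. Only finitely many labels visit $0$ in bounded time, so the last property holds at all times. The order statistics $\dots\le X_{-1}\le X_0$ are therefore well defined, continuous and adapted.

Subtracting two drifts shows that $A<\infty$ at a.e.\ time. Thus $Y$ is a Dyson system with
\[
H=\lim_{r\to\infty}\Bigl(\sum_{|Y_l|<r}Y_l\phi(Y_l)+\frac{2\sqrt r}\pi\Bigr).
\]
The quantities $A$, $H$ and $M^f$ do not depend on the labelling. Lemma~\ref{l:int} and It\^o's formula, applied to $Y$, therefore verify the hypotheses of Lemma~\ref{l:recover} for $X$. So $(X,H)$ is an ordered Dyson system, and Proposition~\ref{p:coll} gives (a) and (b). The capacity statement follows from \eqref{polar}.
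\end{proof}

We finish by checking that the two integral tests meet, in the Gibbsian setting studied by Inukai \cite{Inukai}.

\begin{prop}\label{p:gibbs}
Let $w:[0,\infty)\to[0,1]$ be continuous, positive on $(0,\infty)$, and equal to $1$ on $[1,\infty)$. Let $\mu$ be a grand canonical Gibbs measure with activity one and pair potential $-\log w(|x-y|)$. Then
\[
\Cap(\mathscr C)=0\iff\int_0^1\frac{dt}{w(t)}=\infty .
\]
\end{prop}

\begin{proof}
The conditional sector densities in $I_r$ are products of values of $w$, divided by a partition function in $[1,e^{2r}]$. They are bounded and continuous, so the form is closable \cite[Lemma 3.1]{AS1}. Since the potential is nonnegative, $\rho_2(x,y)\le w(|x-y|)$. If the integral diverges, Theorem~\ref{t:non} applies.

Two points in $I_1$ do not interact with the exterior of $I_3$. The two-particle sector of $I_3$ thus gives \eqref{minor} with $\delta=1$, weight $w(t)$, and $\nu$ the product of $e^{-6}\mathbf 1_{(-1,0)}dx$ with the law of $\theta|_{I_3^c}$. If the integral converges, Theorem~\ref{t:col} applies.
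\end{proof}

For example, if $w(t)=t|\log t|^a$ near $0$, then $\mathscr C$ has zero capacity exactly when $a\le1$. Neither criterion of \cite{AS1} covers $a>0$.

\begin{thebibliography}{99}
\small
\bibitem{AGZ} G.~W. Anderson, A.~Guionnet and O.~Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{AL} T.~Assiotis and F.~Li. Infinite-dimensional Dyson Brownian motion(s). arXiv:2609.26386.
\bibitem{AS1} T.~Assiotis and K.~Suzuki. Collision and non-collision for diffusions on configuration space. arXiv:2607.22333.
\bibitem{AS2} T.~Assiotis and K.~Suzuki. $\Sine_\beta$ is tail trivial. arXiv:2610.10849.
\bibitem{Bertoin} J.~Bertoin. Subordinators: examples and applications. In \emph{Lecture Notes in Math.} 1717, Springer, 1999.
\bibitem{BDLL} C.~Bertucci, M.~Debbah, J.-M. Lasry and P.-L. Lions. A spectral dominance approach to large random matrices. arXiv:2105.08983.
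\bibitem{CL97} E.~C\'epa and D.~L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107 (1997), 429--449.
\bibitem{CL07} E.~C\'epa and D.~L\'epingle. No multiple collisions for mutually repelling Brownian particles. In \emph{S\'eminaire de Probabilit\'es XL}, Springer, 2007.
\bibitem{CF} Z.-Q. Chen and M.~Fukushima. \emph{Symmetric Markov Processes, Time Change, and Boundary Theory}. Princeton University Press, 2012.
\bibitem{CT} M.~G. Crandall and L.~Tartar. Some relations between nonexpansive and order preserving mappings. \emph{Proc. Amer. Math. Soc.} 78 (1980), 385--390.
\bibitem{DHLM} D.~Dereudre, A.~Hardy, T.~Lebl\'e and M.~Ma\"ida. DLR equations and rigidity for the Sine-beta process. \emph{Comm. Pure Appl. Math.} 74 (2021), 172--222.
\bibitem{HV} D.~Holcomb and B.~Valk\'o. Overcrowding asymptotics for the $\Sine_\beta$ process. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).
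\bibitem{HZ} J.~Huang and L.~Zhang. A convergence framework for $\Airy_\beta$ line ensemble via pole evolution. arXiv:2411.10586.
\bibitem{HA} N.~Hufnagel and S.~Andraus. Hausdorff dimension of collision times in one-dimensional log-gases. \emph{J. Math. Phys.} 65 (2024).
\bibitem{Inukai} K.~Inukai. Collision or non-collision problem for interacting Brownian particles. \emph{Proc. Japan Acad. Ser. A} 82 (2006).
\bibitem{NV} J.~Najnudel and B.~Vir\'ag. Uniform point variance bounds in classical beta ensembles. \emph{Random Matrices Theory Appl.} 10 (2021).
\bibitem{Osa04} H.~Osada. Non-collision and collision properties of Dyson's model in infinite dimension and other stochastic dynamics whose equilibrium states are determinantal random point fields. In \emph{Stochastic Analysis on Large Scale Interacting Systems}, 2004. arXiv:1502.06072.
\bibitem{Osa12} H.~Osada. Infinite-dimensional stochastic differential equations related to random matrices. \emph{Probab. Theory Related Fields} 153 (2012), 471--509.
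\bibitem{OT} H.~Osada and H.~Tanemura. Infinite-dimensional stochastic differential equations and tail $\sigma$-fields. \emph{Probab. Theory Related Fields} 177 (2020), 1137--1242.
\bibitem{SOsada} S.~Osada. Logarithmic derivatives, conditional densities, and fully labeled ISDEs. arXiv:2612.04987.
\bibitem{RRV} J.~Ram\'irez, B.~Rider and B.~Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24 (2011), 919--944.
\bibitem{RY} D.~Revuz and M.~Yor. \emph{Continuous Martingales and Brownian Motion}, 3rd ed. Springer, 1999.
\bibitem{RS} L.~C.~G. Rogers and Z.~Shi. Interacting Brownian particles and the Wigner law. \emph{Probab. Theory Related Fields} 95 (1993), 555--570.
\bibitem{Tsai} L.-C. Tsai. Infinite dimensional stochastic differential equations for Dyson's model. \emph{Probab. Theory Related Fields} 166 (2016), 801--850.
\end{thebibliography}

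\end{document}
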